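\documentclass[12pt]{article}
\usepackage[a4paper,hmargin=2.3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Hol}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\begin{document}
\title{Measurably holomorphic functions and Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Answering a question of Mackey, Weiss proved that every free probability preserving action of $\C$ carries a measurably entire function. The same is now known for $\C^n$. We settle the corresponding problem for all bounded symmetric domains. Such a domain has an invariant probability measure on its non-constant holomorphic functions if and only if its automorphism group does not have Kazhdan's property (T). No growth or moment condition is imposed. Every free action carries a measurably holomorphic function if and only if the domain is the disc: in dimension two or more the Poisson action carries none. The non-existence results follow from a form of Koecher's principle for invariant measures, which makes invariant random quasi-plurisubharmonic functions exponentially integrable.
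\end{abstract}

\section{Introduction}

Let $\Omega\subset\C^n$ be a domain, and let $G$ be a connected Lie group acting on it transitively by biholomorphic maps. Two cases will concern us. In the first, $\Omega=\C^n$ and $G$ is the group of translations. In the second, $\Omega$ is a \underline{bounded symmetric domain} and $G$ is the identity component of its automorphism group. Such a domain is a product of irreducible ones. The irreducible domains of rank one are the balls $\B^n$, beginning with the disc $\D=\B^1$. The smallest irreducible domain of higher rank is the Siegel domain of genus two.

By a \underline{$G$-action} we mean a measure preserving Borel action of $G$ on a standard probability space $(X,\mathcal B,\mu)$. It is \underline{free} if almost every point has trivial stabilizer. The group also acts on the space $\Hol(\Omega)$ of holomorphic functions, by $f\mapsto f\circ g^{-1}$. An invariant probability measure on $\Hol(\Omega)$ is \underline{non-trivial} if it gives no mass to the constants.

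\begin{defn}
A \underline{measurably holomorphic function} for a $G$-action is a measurable map $x\mapsto F_x$ from $X$ to $\Hol(\Omega)$ such that $F_x$ is non-constant for almost every $x$, and for each $g\in G$ we have $F_{gx}=F_x\circ g^{-1}$ for almost every $x$.
\end{defn}

For $\Omega=\C$ this is the notion of a measurably entire function. The law of $F_x$ is a non-trivial invariant measure, so there are two existence problems, the second more demanding than the first.

\begin{quest}\label{q:main}
\begin{enumerate}[label=(\roman*)]
\item Is there a non-trivial invariant probability measure on $\Hol(\Omega)$?
\item Does every free $G$-action carry a measurably holomorphic function?
\end{enumerate}
\end{quest}

Mackey asked (ii) for the plane. In the flat case both answers are positive.

\begin{thm}[Weiss \cite{W} for $n=1$, Gl\"ucksam and Weiss \cite{GW} in general]\label{thm:Weiss}
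Every free $\C^n$-action carries a measurably entire function.
\end{thm}

The growth of measurably entire functions was studied by Buhovsky, Gl\"ucksam, Logunov and Sodin \cite{BGLS}, and for arbitrary free actions by Gl\"ucksam \cite{G}. Slutsky, Sodin and Wennman \cite{SSW} developed a general equivariant theory in the Borel setting, and Duckworth and Slutsky \cite{DS} showed that measurably entire functions can separate points. These constructions use nested Rokhlin towers or their Borel analogues, which are not available for non-amenable groups.

For the disc, (i) has a positive answer: move the modular function $j$ by a random element of $SL_2(\Z)\backslash SL_2(\R)$. Ivrii and Kreitner \cite{IK} recently studied invariant measures on $\Hol(\D)$ and obtained a sharp result on their growth. We know of no earlier answer to either question for a bounded symmetric domain of dimension at least two.

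In this paper we answer both questions for every bounded symmetric domain. Call a $G$-action \underline{tempered} if the representation of $G$ on the space $L^2_0(\mu)$ of functions with mean zero is weakly contained in the regular representation. The basic example is the \underline{Poisson action}, that is, the action by translations on the Poisson point process on $G$ with Haar intensity. It is free and tempered.

\begin{thm}\label{thm:main}
Let $\Omega$ be a bounded symmetric domain.
\begin{enumerate}[label=(\alph*)]
\item There is a non-trivial invariant probability measure on $\Hol(\Omega)$ if and only if some irreducible factor of $\Omega$ is a ball, that is, if and only if $G$ does not have Kazhdan's property (T). Moreover, for any invariant probability measure, almost every function is independent of the variables in the irreducible factors of rank at least two.
\item Every free $G$-action carries a measurably holomorphic function if and only if $\Omega$ is the disc. If $\dim\Omega\ge2$, then no tempered action carries one.
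\end{enumerate}
\end{thm}

Thus there are three kinds of irreducible domains. The disc behaves like the plane. On a ball of dimension at least two, some free actions carry a function and others do not. In higher rank no action does.

The difficulty in proving non-existence is that nothing is assumed about the size of the functions. If $|F_x(0)|$ has a finite moment, then the sub-mean inequality forces $F_x$ to be constant, in every $\Omega$. But the functions that do exist have very heavy tails: in the plane even $(\log_+\log_+|F_x(0)|)^{1+\eps}$ is never integrable \cite[Theorem 3]{BGLS}. So integration by parts, and with it the usual vanishing theorems, cannot be applied. We prove that under our hypotheses integrability is automatic. Let $b(z)$ be the logarithm of the Bergman kernel of $\Omega$ on the diagonal.

\begin{thm}\label{thm:int}
Let $\Omega$ be a bounded symmetric domain of dimension at least two. There exists $\alpha=\alpha(\Omega)>0$ with the following property. Let $\lambda$ be an invariant probability measure on the space $C(\Omega)$ of real continuous functions, such that $u+b$ is plurisubharmonic for $\lambda$-almost every $u$. Assume that either
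\begin{enumerate}[label=(\Roman*)]
\item $\Omega$ is irreducible of rank at least two and $\lambda$ is ergodic, or
\item the action of $G$ on $(C(\Omega),\lambda)$ is tempered.
\end{enumerate}
Then
\[
\int e^{\alpha u(0)}\,d\lambda(u)<\infty .
\]
\end{thm}

Koecher's principle \cite{Ko} states that a holomorphic Siegel modular form of genus at least two automatically has moderate growth. Theorem \ref{thm:int} extends this from lattices to arbitrary invariant measures.

\begin{cor}\label{cor:K}
Let $\Omega$ be irreducible of rank at least two, and let $k\ge1$ be an integer. Let $\lambda$ be a probability measure on $\Hol(\Omega)$ which is invariant under all the maps $f\mapsto(f\circ g)(\det g')^k$, $g\in G$. Then $\lambda$-almost every $f$ satisfies
\[
|f(z)|\le C_f\dist(z,\partial\Omega)^{-Ak},\qquad z\in\Omega,
\]
where $A$ depends only on $\Omega$.
\end{cor}

The proof of Theorem \ref{thm:int} takes place in an embedded two-dimensional ball or bidisc. There we compare two estimates for the set where $u$ is large. If this set has small density, decay of matrix coefficients bounds its size around a typical one of its points. On the other hand, the maximum principle forces it to spread. The first estimate allows, up to polynomial factors, exactly the size of a complex geodesic, so it is not enough to know that the set contains complex curves. Lemma \ref{lem:disc} gains an exponential factor over this critical size.

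Two ingredients have predecessors. Fr\k{a}czyk and Lowe \cite{FL} played the volume growth of minimal submanifolds against decay of matrix coefficients in order to prove waist inequalities. In the ball, the Levi forms of potentials like those in Lemma \ref{lem:disc} were used by Dey and Kapovich \cite{DK} and by Sarem \cite{Sa} to study Kleinian groups of critical exponent at most two.

For the bidisc there is a range of actions that our results do not reach.

\begin{quest}
Let $\Omega=\D^2$, and consider a $G$-action for which each of the two factors of $G$ has a spectral gap on $L^2_0(\mu)$. Can it carry a measurably holomorphic function?
\end{quest}

\subsection{Notation}
Bounded symmetric domains are taken in their Harish-Chandra realization. In particular they are convex and invariant under $z\mapsto e^{it}z$. The stabilizer of $0$ in $G$ is denoted by $K$, and Lebesgue measure by $m$. Spaces of functions carry the topology of locally uniform convergence. The letters $c$ and $C$ stand for positive constants that may change from line to line.

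\section{Preliminary lemmas}
In this section and the next, $Y$ is one of two model domains, $H$ is a group acting transitively on it, and $V$ is an invariant measure. For $z\in Y$ and $y\in\overline Y$ we define $\langle z,y\rangle$ and $N(z,y)$ as follows.
\[
\begin{array}{c|c|c|c|c}
Y&H&\langle z,y\rangle&N(z,y)&dV(y)\\ \hline
\rule{0pt}{14pt}\B^2&SU(2,1)&z_1\bar y_1+z_2\bar y_2&1-\langle z,y\rangle&N(y,y)^{-3}dm\\[2pt]
\D^2&SU(1,1)^2&\frac12(z_1\bar y_1+z_2\bar y_2)&(1-z_1\bar y_1)^{1/2}(1-z_2\bar y_2)^{1/2}&N(y,y)^{-4}dm
\end{array}
\]
Let $\|z\|^2=\langle z,z\rangle$ for $z\in\C^2$. In both cases $\|y\|\le1$ on $\overline Y$. Let $d$ be the Kobayashi distance, and let $B(a,R)$ be the closed ball in this metric. Thus $B(0,R)=\tanh R\cdot\overline Y$. The kernel
\[
\Phi(z,y)=\frac{N(z,z)N(y,y)}{|N(z,y)|^2},\qquad z,y\in Y,
\]
satisfies $\Phi(hz,hy)=\Phi(z,y)$ for $h\in H$. Note that
\[
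\frac{\Phi(z,y)}{\Phi(0,y)}=P_y(z),\qquad\text{where}\quad P_y(z):=\frac{N(z,z)}{|N(z,y)|^2},
\]
and that $P_y(z)$ is continuous on $\{z\in Y,\ y\in\overline Y\}$.

\subsection{Complex analysis lemmas}
A \underline{small disc centered at $a$} is a continuous map $f:\overline\D\to B(a,1)$, holomorphic in $\D$, with $f(0)=a$. The first lemma says that a potential of $\Phi$ can always be lowered by a definite factor on the \emph{whole} boundary of some small disc.

\begin{lem}\label{lem:disc}
There exists $\theta\in(0,1)$ with the following property. Let $\sigma$ be a finite positive measure with compact support in $Y$, and let $\phi(z)=\int\Phi(z,y)\,d\sigma(y)$. Then for every $a\in Y$ there is a small disc $f$ centered at $a$ such that
\[
\phi(f(\zeta))\le\theta\,\phi(a)\qquad\text{whenever }|\zeta|=1 .
\]
\end{lem}

\begin{proof}
By invariance of $\Phi$ we may assume that $a=0$. We may also assume that $\sigma\ne0$. Then $\phi/\phi(0)=\phi_\nu$, where
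\[
\phi_\nu(z):=\int P_y(z)\,d\nu(y)
\]
and $d\nu=\Phi(0,y)\,d\sigma/\phi(0)$ is a probability measure. We will treat all probability measures $\nu$ on the compact set $\overline Y$.

\medskip\noindent\underline{The Taylor expansion.}
As $z\to0$, uniformly in $y\in\overline Y$,
\[
N(z,z)=1-\|z\|^2+O(\|z\|^4),\qquad
\frac1{N(z,y)}=1+\langle z,y\rangle+q_y(z)+O(\|z\|^3),
\]
where
\[
q_y(z)=\langle z,y\rangle^2\ \text{ for }\B^2,\qquad
q_y(z)=\langle z,y\rangle^2+\tfrac18(z_1\bar y_1-z_2\bar y_2)^2\ \text{ for }\D^2 .
\]
Therefore
\begin{equation}\label{eq:taylor}
\phi_\nu(z)=1+2\re\big(\ell(z)+q(z)\big)-L(z)+O(\|z\|^3),
\end{equation}
with
\[
\ell(z)=\int\langle z,y\rangle\,d\nu,\qquad q(z)=\int q_y(z)\,d\nu,\qquad
L(z)=\|z\|^2-\int|\langle z,y\rangle|^2\,d\nu .
\]
Here $\ell$ is complex linear, $q$ is a holomorphic quadratic form, and $L$ is a Hermitian form. By the Cauchy--Schwarz inequality, $L\ge0$.

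\medskip\noindent\underline{A disc for a fixed $\nu$.}
We claim that there are $v,w\in\C^2$ with $\|v\|=1$ such that
\begin{equation}\label{eq:vw}
\ell(v)=0,\qquad q(v)+\ell(w)=0,\qquad L(v)>0 .
\end{equation}
The two equations can always be solved. If $\ell\not\equiv0$, take a unit vector $v\in\ker\ell$ and solve for $w$. If $\ell\equiv0$, take $w=0$ and a unit vector with $q(v)=0$, which exists because $q$ is a quadratic form in two complex variables. If $L(v)>0$ we are done.

Suppose that $L(v)=0$. By the equality case of the Cauchy--Schwarz inequality, $\nu$ is carried by the circle $\{\tau v:|\tau|=1\}$. In particular $v\in\overline Y$, so that $|v_1|=|v_2|=1$ in the case of the bidisc. In both cases $q_v(v)=1$. We have
\[
\ell(z)=\langle z,v\rangle\int\bar\tau\,d\nu,\qquad q(z)=q_v(z)\int\bar\tau^2\,d\nu .
\]
Now $\ell(v)=0$ gives $\ell\equiv0$. Hence $q(v)=-\ell(w)=0$, which gives $q\equiv0$. Let $v'$ be a unit vector orthogonal to $v$. Then $L(v')=1$, and the pair $(v',0)$ satisfies \eqref{eq:vw}. This proves the claim.

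By \eqref{eq:taylor} and \eqref{eq:vw},
\[
\phi_\nu(\zeta v+\zeta^2w)=1-L(v)|\zeta|^2+O(|\zeta|^3).
\]
So for small $r>0$ the map $f(\zeta)=r\zeta v+r^2\zeta^2w$ is a small disc centered at $0$, and $\max_{|\zeta|=1}\phi_\nu(f(\zeta))<1$.

\medskip\noindent\underline{Uniformity.}
For a fixed small disc $f$, the function $P_y(f(\zeta))$ is uniformly continuous on $\overline Y\times\partial\D$. Hence $\max_{|\zeta|=1}\phi_\nu(f(\zeta))$ is continuous in $\nu$ for the weak$^*$ topology. The infimum of this quantity over all small discs centered at $0$ is thus an upper semicontinuous function of $\nu$, and it is smaller than $1$ at every $\nu$. The set of probability measures on $\overline Y$ is compact, so this function has a maximum smaller than $1$. Choose $\theta\in(0,1)$ larger than that maximum.
\end{proof}

We say that $u\in C(Y)$ has \underline{property (M)} if every small disc $f$ satisfies
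\[
u(f(0))\le\max_{|\zeta|=1}u(f(\zeta))+1 .
\]
For $u\in C(Y)$ we write $u^*(z)=\max_{B(z,1)}u$. The next lemma shows that one large value of such a function produces many others.

\begin{lem}\label{lem:spread}
There exists $c_0>0$ such that if $u$ has property (M), $t\in\R$, $k\ge1$ is an integer, and $u^*(0)\ge t+k$, then
\[
\int_{B(0,k+2)\cap\{u^*\ge t\}}\Phi(0,y)\,dV(y)\ge c_0\,\theta^{-k}.
\]
\end{lem}

\begin{proof}
Let $S=B(0,k+2)\cap\{u^*\ge t\}$ and $\phi(z)=\int_S\Phi(z,y)\,dV(y)$. We need a lower bound for $\phi(0)$. Choose $z_0\in B(0,1)$ with $u(z_0)\ge t+k$. Given $z_j$, take the small disc centered at $z_j$ provided by Lemma \ref{lem:disc}, and let $z_{j+1}$ be a point of its boundary where $u$ is largest. Then
\[
d(z_j,z_{j+1})\le1,\qquad u(z_{j+1})\ge u(z_j)-1,\qquad\phi(z_{j+1})\le\theta\,\phi(z_j).
\]
After $k$ steps we have $z_k\in B(0,k+1)$ and $u(z_k)\ge t$. It follows that $B(z_k,1)\subset S$, and by invariance
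\[
\theta^k\phi(z_0)\ge\phi(z_k)\ge\int_{B(0,1)}\Phi(0,y)\,dV(y)>0 .
\]
Finally, $\phi(z_0)\le C\phi(0)$, where $C$ is the maximum of $P_y(z)$ over $z\in B(0,1)$ and $y\in\overline Y$.
\end{proof}

\subsection{Ergodic theoretic lemmas}
A unitary representation is \underline{tempered} if it is weakly contained in the regular representation. This property passes to subrepresentations and to restrictions to closed subgroups, and it is preserved by pulling back along a finite covering. We use three known results.

\begin{enumerate}[label=($R_\arabic*$)]
\item \cite[Theorem 1]{CHH}. A unitary representation $\pi$ is tempered if, for a dense set of vectors $\xi$, the function $h\mapsto(\pi(h)\xi,\xi)$ belongs to $L^{2+\eps}$ for every $\eps>0$.
\item \cite[Theorem 2]{CHH}. Let $\pi$ be a tempered representation of a connected semisimple Lie group with finite center, and let $\xi,\eta$ be fixed by a maximal compact subgroup. Then $|(\pi(h)\xi,\eta)|\le\Xi(h)\|\xi\|\|\eta\|$, where $\Xi$ is Harish-Chandra's function.
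\item \cite[Theorem 1.1]{Oh}, extending work of Howe. Let $G$ be a connected simple Lie group with trivial center and real rank at least two, with maximal compact subgroup $K$. Let $\mathcal S$ be a set of positive restricted roots $\gamma$, such that $2\gamma$ is not a root and no sum or difference of two distinct members of $\mathcal S$ is a root. Let $\pi$ be a unitary representation without non-zero invariant vectors, and let $\xi$ be $K$-finite. Then for $k_1,k_2\in K$ and $a$ in the closed positive Weyl chamber,
\[
|(\pi(k_1ak_2)\xi,\xi)|\le C_\xi\prod_{\gamma\in\mathcal S}\big(1+\gamma(\log a)\big)e^{-\gamma(\log a)/2}.
\]
\end{enumerate}

\begin{lem}\label{lem:mix}
There is a function $\Xi$ on $Y$ satisfying
\begin{equation}\label{eq:W}
\int_{B(0,R)}\Phi(0,y)\,\Xi(y)\,dV(y)\le CR^4,\qquad R\ge1,
\end{equation}
with the following property. For every tempered $H$-action on $(X,\mathcal B,\mu)$, every $h\in H$, and all measurable sets $A,A'$ invariant under the stabilizer of $0$,
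\[
\mu(A'\cap hA)\le\mu(A)\mu(A')+\Xi(h0)\sqrt{\mu(A)\mu(A')}.
\]
\end{lem}

\begin{proof}
Let $\Xi$ be Harish-Chandra's function of $H$, regarded as a function on $Y$. The last inequality is $(R_2)$ applied to $\mathbf 1_A-\mu(A)$ and $\mathbf 1_{A'}-\mu(A')$. At a point at distance $t$ from the origin, Harish-Chandra's function is at most $C(1+t)e^{-t}$ for $SU(1,1)$, and at most $C(1+t)e^{-2t}$ for $SU(2,1)$. In both model domains this gives
\[
\Xi(y)\le C\big(1+d(0,y)\big)^2N(y,y).
\]
Also $\Phi(0,y)=N(y,y)$. The measure $N(y,y)^2dV$ equals $(1-|y|^2)^{-1}dm$ in the ball and $\prod_j(1-|y_j|^2)^{-1}dm$ in the bidisc. It gives mass at most $CR^2$ to $B(0,R)$, and \eqref{eq:W} follows.
\end{proof}

\begin{lem}\label{lem:sub}
Let $\Omega$ be a bounded symmetric domain of dimension at least two. There are a model domain $Y$, a linear embedding $Y\subset\Omega$, and a homomorphism $\iota:H\to G$ compatible with it, with the following property. If $\pi$ is a unitary representation of $G$ and either
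\begin{enumerate}[label=(\Roman*)]
\item $\Omega$ is irreducible of rank at least two and $\pi$ has no non-zero invariant vector, or
\item $\pi$ is tempered,
\end{enumerate}
then $\pi\circ\iota$ is tempered.
\end{lem}

\begin{proof}
If $\Omega$ has rank one, it is a ball, and we take a coordinate copy of $\B^2$. If $\Omega$ has rank $r\ge2$, the polydisc theorem \cite{Wo} gives a linear embedding $\D^r\subset\Omega$ and a compatible homomorphism $SU(1,1)^r\to G$ with finite kernel. We take the first two factors. In both cases $\iota$ has finite kernel and closed image, which settles case (II).

In case (I) the group $G$ is simple with trivial center. Let $a(t_1,\dots,t_r)\in G$ be the product of the hyperbolic translations that move $0$ to $\tanh t_j$ in the $r$ discs. These elements form a maximal split torus of $G$. The restricted roots are $\pm2t_j$, $\pm t_i\pm t_j$ for $i\ne j$, and possibly $\pm t_j$, see \cite{Wo}. The Weyl group contains the permutations of the $t_j$. Every element of $\iota(H)$ has the form $k_1a(t_1,t_2,0,\dots,0)k_2$ with $k_1,k_2\in K$ and $t_1,t_2\ge0$. Applying $(R_3)$ to $\mathcal S=\{2t_1,2t_2\}$, we bound the matrix coefficient of a $K$-finite vector $\xi$ at this element by
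\[
C_\xi(1+2t_1)(1+2t_2)e^{-t_1-t_2}.
\]
The radial part of Haar measure on $H$ is $\sinh2t_1\sinh2t_2\,dt_1dt_2$, so the coefficient is in $L^{2+\eps}(H)$ for every $\eps>0$. The $K$-finite vectors are dense, and $(R_1)$ applies.
\end{proof}

\section{A tail estimate}
We now compare the lower bound of Lemma \ref{lem:spread} with the upper bound of Lemma \ref{lem:mix}. Only Lemma \ref{lem:sub} and the following statement will be needed afterwards.

\begin{lem}\label{lem:tail}
There exists an integer $k\ge1$, depending only on $Y$, with the following property. Let $\lambda$ be an $H$-invariant probability measure on $C(Y)$ such that the action on $(C(Y),\lambda)$ is tempered and $\lambda$-almost every $u$ has property (M). Then
\[
\int e^{u^*(0)/k}\,d\lambda(u)<\infty .
\]
\end{lem}

\begin{proof}
Put
\[
I_k=\int_{B(0,k+2)}\Phi(0,y)\,dV(y),\qquad J_k=\int_{B(0,k+2)}\Phi(0,y)\,\Xi(y)\,dV(y).
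\]
By \eqref{eq:W}, $J_k$ grows at most polynomially. We can therefore fix $k$ with
\begin{equation}\label{eq:k}
c_0\,\theta^{-k}\ge4J_k .
\end{equation}
Let $A_t=\{u:u^*(0)\ge t\}$ and $p(t)=\lambda(A_t)$. The set $A_t$ is invariant under the stabilizer of $0$. If $y=h0$, then $hA_t=\{u:u^*(y)\ge t\}$. By Lemma \ref{lem:mix},
\[
\lambda\{u\in A_{t+k}:u^*(y)\ge t\}\le p(t)p(t+k)+\Xi(y)\sqrt{p(t)p(t+k)} .
\]
Integrate the inequality of Lemma \ref{lem:spread} over $u\in A_{t+k}$. By Fubini's theorem and \eqref{eq:k},
\[
4J_k\,p(t+k)\le I_k\,p(t)p(t+k)+J_k\sqrt{p(t)p(t+k)} .
\]
If $p(t)\le2J_k/I_k$, then the first term on the right is at most $2J_k\,p(t+k)$, and we obtain
\[
p(t+k)\le\tfrac14\,p(t).
\]
Since $u^*(0)$ is finite, there is $t_0$ with $p(t_0)\le2J_k/I_k$. By induction $p(t_0+jk)\le4^{-j}$ for all $j\ge0$. As $e<4$, the lemma follows.
\end{proof}

\section{The proofs of the main results}

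\subsection{Invariant quasi-plurisubharmonic functions are exponentially integrable}
We prove Theorem \ref{thm:int}. Take $Y\subset\Omega$ and $\iota$ from Lemma \ref{lem:sub}, and put
\[
C_1=1+\max_{B(0,1)}b-b(0),
\]
where $B(0,1)$ is the metric ball in $Y$. Suppose that $u+b$ is plurisubharmonic. For $g\in G$ the function $b-b\circ g=\log|\det g'|^2$ is pluriharmonic, so $u\circ g+b$ is plurisubharmonic too.

Let $f$ be a small disc in $Y$ centered at $h0$, where $h\in H$. Then $h^{-1}\circ f$ is a small disc centered at $0$. The maximum principle for $u\circ\iota(h)+b$ on this disc gives
\[
u(f(0))\le\max_{|\zeta|=1}u(f(\zeta))+C_1 .
\]
Thus $u|_Y/C_1$ has property (M).

Let $\lambda'$ be the image of $\lambda$ under $u\mapsto u|_Y/C_1$. It is $H$-invariant, and $L^2_0(\lambda')$ is an $H$-subrepresentation of $L^2_0(\lambda)$. In case (I), ergodicity means that $L^2_0(\lambda)$ has no non-zero $G$-invariant vector. So in both cases $L^2_0(\lambda')$ is tempered, by Lemma \ref{lem:sub}. Lemma \ref{lem:tail} now proves the theorem with $\alpha=1/(kC_1)$.\qed

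\subsection{Invariant plurisubharmonic functions are constant}
\begin{lem}\label{lem:Liou}
Let $\lambda$ be an invariant probability measure on $C(\Omega)$ carried by plurisubharmonic functions. Assume that $\Omega$ is irreducible of rank at least two, or that $\dim\Omega\ge2$ and the action on $(C(\Omega),\lambda)$ is tempered. Then $\lambda$-almost every function is constant.
\end{lem}

\begin{proof}
In the first case we may assume that $\lambda$ is ergodic, by the ergodic decomposition. Since $b$ is plurisubharmonic, Theorem \ref{thm:int} applies to the law of $u/\alpha$. Hence $\int e^{u(0)}d\lambda<\infty$. Fix $z\in\Omega$. By the sub-mean inequality and Jensen's inequality,
\[
e^{u(0)}\le\exp\Big(\frac1{2\pi}\int_0^{2\pi}u(e^{it}z)\,dt\Big)\le\frac1{2\pi}\int_0^{2\pi}e^{u(e^{it}z)}\,dt .
\]
By invariance, the two ends have the same finite expectation. So almost surely both inequalities are equalities. Then the continuous function $t\mapsto u(e^{it}z)$ is constant and equal to $u(0)$. Let $z$ run over a countable dense set.
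\end{proof}

\subsection{Invariant automorphic forms have moderate growth}
We prove Corollary \ref{cor:K}. We may assume that $\lambda$ is ergodic. Put $u_f=\max\{0,\frac2k\log|f|-b\}$. This function is continuous and $u_f+b$ is plurisubharmonic. Replacing $f$ by $(f\circ g)(\det g')^k$ replaces $u_f$ by $u_f\circ g$. By Theorem \ref{thm:int} and Fubini's theorem, almost surely
\[
\int_\Omega|f|^{2\alpha/k}e^{-\alpha b}\,dm\le\int_\Omega e^{\alpha u_f}\,dm<\infty .
\]
Let $\delta=\dist(z,\partial\Omega)$. On the Euclidean ball of radius $\delta/2$ about $z$ we have $e^b\le C\delta^{-2n}$, by the elementary upper bound for the Bergman kernel. The sub-mean inequality on this ball gives $|f(z)|^{2\alpha/k}\le C_f\,\delta^{-2n(1+\alpha)}$. So we may take $A=n(1+1/\alpha)$.\qed

\subsection{Every ball has a non-trivial invariant measure}
\begin{lem}\label{lem:ball}
For every $n\ge1$ there is a non-trivial invariant probability measure on $\Hol(\B^n)$.
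\end{lem}

\begin{proof}
We compose an invariant random entire function with a random holomorphic function that has invariant increments. The second function is the Gaussian process of the kernel that underlies the Haagerup property of $SU(n,1)$, see \cite{FH}.

Here $\langle\cdot,\cdot\rangle$ is the standard inner product of $\C^n$. Let $\xi_\beta$ be independent standard complex Gaussian variables, indexed by the non-zero multi-indices, and put
\[
\mathsf g(z)=\sum_{\beta\ne0}\xi_\beta\sqrt{\frac{(|\beta|-1)!}{\beta!}}\,z^\beta,
\qquad\text{so that}\qquad
\mathbb E\big[\mathsf g(z)\overline{\mathsf g(w)}\big]=-\log(1-\langle z,w\rangle).
\]
The covariance is locally bounded, so almost surely $\mathsf g$ is holomorphic in $\B^n$. It is almost surely non-constant. Every automorphism $g$ of the ball satisfies \cite[Theorem 2.2.5]{Ru}
\[
\frac{(1-\langle gz,gw\rangle)(1-\langle g0,g0\rangle)}{(1-\langle gz,g0\rangle)(1-\langle g0,gw\rangle)}=1-\langle z,w\rangle .
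\]
Taking logarithms, we see that $\widetilde{\mathsf g}:=\mathsf g\circ g-\mathsf g(g0)$ has the same covariance as $\mathsf g$. Both are circularly symmetric Gaussian processes, so they have the same law.

By Theorem \ref{thm:Weiss} there is a random non-constant entire function $E$ on $\C$ with translation invariant law. Take it independent of $\mathsf g$, and let $F=E\circ\mathsf g$. Then $F$ is almost surely non-constant, and
\[
F\circ g=\widetilde E\circ\widetilde{\mathsf g},\qquad\text{where}\quad\widetilde E(\zeta)=E\big(\zeta+\mathsf g(g0)\big).
\]
Conditionally on $\mathsf g$, the function $\widetilde E$ has the law of $E$. So $(\widetilde E,\widetilde{\mathsf g})$ has the law of $(E,\mathsf g)$, and $F\circ g$ has the law of $F$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
(a) The group $G$ is the product of the groups of the irreducible factors. It has property (T) exactly when all of these do, that is, when no factor is a ball \cite{BHV}. If some factor is a ball, pull back the measure of Lemma \ref{lem:ball} by the projection to that factor.

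Now let $\Omega=\Omega_1\times\Omega'$, where $\Omega_1$ is irreducible of rank at least two and $\Omega'$ may be a point. Let $\lambda$ be an invariant probability measure on $\Hol(\Omega)$. For each $z'\in\Omega'$ the law of $\re f(\cdot,z')$ is an invariant measure on plurisubharmonic functions on $\Omega_1$. By Lemma \ref{lem:Liou}, $f(\cdot,z')$ is almost surely constant. Letting $z'$ run over a countable dense set, we find that almost every $f$ is independent of the variable in $\Omega_1$. If no factor is a ball, then almost every $f$ is constant.

(b) Let $\dim\Omega\ge2$, and suppose that a tempered action carries a measurably holomorphic function $F$. Let $\lambda$ be the law of $\re F_x$. Then $L^2_0(\lambda)$ is a subrepresentation of $L^2_0(\mu)$, so it is tempered. By Lemma \ref{lem:Liou}, $F_x$ is almost surely constant, a contradiction.

The Poisson action is free \cite{AM}. By the Wiener--It\^o decomposition, its space $L^2_0$ is the sum of the positive symmetric tensor powers of $L^2(G)$. This is contained in a multiple of the regular representation, so the action is tempered. Thus Question \ref{q:main}(ii) has a negative answer whenever $\dim\Omega\ge2$. The remaining case, $\Omega=\D$, is Lemma \ref{lem:D} below.\qed

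\section{Construction in the disc}
\begin{lem}\label{lem:D}
Every free action of $G=\operatorname{Aut}(\D)$ carries a measurably holomorphic function.
\end{lem}

As in \cite{BGLS,G}, we first build a subharmonic weight and then use H\"ormander's $L^2$ theory. In place of Rokhlin towers we use a height function without local maxima. This is a simple instance of the one-ended forests of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}.

In this section $d$ and $B(a,R)$ refer to the hyperbolic metric of $\D$, with $d(0,z)=\operatorname{artanh}|z|$. We write $dV=(1-|z|^2)^{-2}dm$, and $\Delta=(1-|z|^2)^2\partial\bar\partial$ is the invariant Laplacian. We discard invariant null sets freely, and assume that the action is free everywhere.

\subsection{A height function without local maxima}
A free Borel action of a locally compact second countable group has cocompact cross-sections that are lacunary with respect to any given compact neighborhood of the identity \cite{Sl}. So there are a Borel set $\mathcal C\subset X$ and $R_0>0$ such that, for every $x$, the set
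\[
\Gamma_x=\{g\in G:g^{-1}x\in\mathcal C\}
\]
has two properties. The points $g0$, $g\in\Gamma_x$, are at mutual distances greater than $2$, and every point of $\D$ is within distance $R_0$ of one of them. Note that $\Gamma_{hx}=h\Gamma_x$. Since $G$ is unimodular, $\mathcal C$ carries a probability measure $\nu$ that is invariant under the orbit equivalence relation, and $\nu$-null sets have $\mu$-null saturation \cite[Proposition 4.3]{KPV}.

Join $y\in\mathcal C$ to $g^{-1}y$ when $g\in\Gamma_y\setminus\{e\}$ and $d(0,g0)\le2R_0+1$. This defines a Borel graph of bounded degree. Its components are the intersections of $\mathcal C$ with the orbits, and they are uniformly quasi-isometric to the hyperbolic plane. In particular, every graph ball of radius $j$ has at least $ce^{cj}$ vertices.

For $j\ge0$ let $D_j\subset\mathcal C$ be a Borel set which is maximal among the sets whose points are at mutual graph distances greater than $j$. Such sets exist by \cite{KST}, and $D_0=\mathcal C$. The balls of radius $\lfloor j/2\rfloor$ about the points of $D_j$ are disjoint, so $\nu(D_j)\le Ce^{-cj}$. From each point of $D_j$ choose, in a Borel way, a shortest path to $D_{j+1}$. By maximality it has length at most $j+1$. Let $Q_j\supset D_j$ be the union of these paths. Then
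\[
\sum_j\nu(Q_j)\le\sum_j(j+2)\,\nu(D_j)<\infty .
\]
By the Borel--Cantelli lemma we may assume that for every $y\in\mathcal C$ there is a largest $j$ with $y\in Q_j$. For this $j$ we have $y\notin D_{j+1}$, and we define
\[
\eta(y)=(j+1)^2-\dist_{\rm graph}(y,D_{j+1})\in[\,j^2+j,\ j^2+2j\,].
\]
Consider the vertex following $y$ on one of the paths forming $Q_j$. Either it has a larger index $j$, or it has the same index and is closer to $D_{j+1}$. In both cases its height $\eta$ is larger. Thus $\eta$ is a Borel function with non-negative integer values, and \emph{every vertex has a neighbor of greater height}.

\subsection{An equivariant subharmonic weight}
Fix a $C^2$ function $\beta$ with compact support in $\D$ such that $\Delta\beta\ge0$ outside $B(0,1)$ and $\Delta\beta\ge1$ on $B(0,2R_0+2)\setminus B(0,1)$. For instance, outside $B(0,1)$ it may be a large multiple of $(\log_+(r/|z|))^3$, where $\tanh(2R_0+2)<r<1$. Let $M=1+\max|\Delta\beta|$ and
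\[
\psi_x(z)=\sum_{g\in\Gamma_x}M^{\eta(g^{-1}x)}\,\beta(g^{-1}z).
\]
The sum is locally finite, and $\psi_{hx}=\psi_x\circ h^{-1}$. We claim that $\Delta\psi_x\ge1$.

If $z$ lies in none of the disjoint discs $B(g0,1)$, then all terms have non-negative Laplacian at $z$, and the term of the nearest point $g0$ contributes at least $1$. If $z\in B(g0,1)$, then only the term of $g$ can have negative Laplacian at $z$. Writing $\eta=\eta(g^{-1}x)$, that term contributes at least $-(M-1)M^{\eta}$. A neighbor of greater height contributes at least $M^{\eta+1}$. The sum of the two is at least $M^\eta\ge1$.

\subsection{The function is holomorphic and not constant}
Let $\gamma\le0$ be supported in $B(0,1)$, smooth away from $0$, and equal to $4\log|z|$ near $0$. Then $\Delta\gamma\ge-C$, while $\Delta\log(1-|z|^2)=-1$. So for a large constant $T$ and every $y\in\mathcal C$, the function
\[
\varphi_y(z)=T\psi_y(z)+6\log(1-|z|^2)+\sum_{g\in\Gamma_y\setminus\{e\}}\gamma(g^{-1}z)
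\]
is subharmonic in $\D$. It is continuous near $0$.

By \cite[Theorem 4.4.4]{Ho}, if $\varphi$ is subharmonic in $\D$ and $e^{-\varphi}$ is integrable near $0$, then some $s\in\Hol(\D)$ satisfies $s(0)=1$ and $\int|s|^2e^{-\varphi}dm<\infty$. After scaling we obtain $s_y\in\Hol(\D)$ with
\begin{equation}\label{eq:s}
s_y(0)\ne0,\qquad\int_\D|s_y|^2e^{-\varphi_y}\,dm\le1 .
\end{equation}
These are Borel conditions on the pair $(y,s_y)$. By the Jankov--von Neumann uniformization theorem, after discarding a null set we may take $y\mapsto s_y$ to be Borel.

Put $f_y(z)=z\,s_y(z)$. This function has a simple zero at $0$. By \eqref{eq:s} and the singularity of $\gamma$, it has a zero of order at least two at $g0$ for every $g\in\Gamma_y\setminus\{e\}$. Since $\gamma\le0$, we also have
\begin{equation}\label{eq:f}
\int_\D|f_y|^2e^{-T\psi_y}(1-|z|^2)^{-4}\,dV\le1 .
\end{equation}
Define
\[
F_x=\sum_{g\in\Gamma_x}f_{g^{-1}x}\circ g^{-1}.
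\]
Let $S\subset\D$ be compact. For $z\in S$ we have $1-|g^{-1}z|^2\le C_S(1-|g0|^2)$. Since $\psi_{g^{-1}x}=\psi_x\circ g$, a change of variables in \eqref{eq:f} gives
\[
\Big(\int_S|f_{g^{-1}x}\circ g^{-1}|^2\,dV\Big)^{1/2}\le C(x,S)\,(1-|g0|^2)^2 .
\]
The points $g0$ are separated, so
\[
\sum_{g\in\Gamma_x}(1-|g0|^2)^2\le C\int_\D(1-|z|^2)^2\,dV<\infty .
\]
Hence the series converges in $L^2_{\rm loc}$, and therefore locally uniformly. The map $x\mapsto F_x\in\Hol(\D)$ is Borel, and $F_{hx}=F_x\circ h^{-1}$ because $\Gamma_{hx}=h\Gamma_x$.

Finally, fix $g\in\Gamma_x$. At the point $g0$ the term of $g$ has a simple zero, and every other term has a zero of order at least two. So $F_x'(g0)\ne0$, and $F_x$ is not constant. This proves Lemma \ref{lem:D} and completes the proof of Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}\small
\bibitem{AM} M. Ab\'ert and S. Mellick, \emph{Point processes, cost, and the growth of rank in locally compact groups}, Israel J. Math. 251 (2022).
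\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.
\bibitem{BGLS} L. Buhovsky, A. Gl\"ucksam, A. Logunov and M. Sodin, \emph{Translation-invariant probability measures on entire functions}, arXiv:1703.08101.
\bibitem{CGMT} C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{DK} S. Dey and M. Kapovich, \emph{A note on complex-hyperbolic Kleinian groups}, Arnold Math. J. 6 (2020).
\bibitem{DS} B. Duckworth and K. Slutsky, \emph{Separating orbits by entire functions}, arXiv:2604.05169.
\bibitem{FH} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974).
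\bibitem{FL} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, preprint, 2024.
\bibitem{G} A. Gl\"ucksam, \emph{Measurably entire functions and their growth}, arXiv:1708.05991.
\bibitem{GW} A. Gl\"ucksam and B. Weiss, \emph{Measurable entire functions II}, arXiv:2507.13182.
\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{IK} O. Ivrii and U. Kreitner, \emph{Invariant probability measures on holomorphic functions on the unit disk}, arXiv:2610.40057.
\bibitem{KST} A. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).
\bibitem{Ko} M. Koecher, \emph{Zur Theorie der Modulformen $n$-ten Grades I}, Math. Z. 59 (1954).
\bibitem{KPV} D. Kyed, H. D. Petersen and S. Vaes, \emph{$L^2$-Betti numbers of locally compact groups and their cross section equivalence relations}, Trans. Amer. Math. Soc. 367 (2015).
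\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.
\bibitem{Sa} W. Sarem, \emph{Holomorphic functions on geometrically finite quotients of the ball}, arXiv:2411.16620.
\bibitem{Sl} K. Slutsky, \emph{Lebesgue orbit equivalence of multidimensional Borel flows: a picturebook}, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem{SSW} K. Slutsky, M. Sodin and A. Wennman, \emph{Equivariant Borel liftings in complex analysis and PDE}, arXiv:2507.12058.
\bibitem{W} B. Weiss, \emph{Measurable entire functions}, Ann. Numer. Math. 4 (1997).
\bibitem{Wo} J. A. Wolf, \emph{Fine structure of Hermitian symmetric spaces}, in: Symmetric Spaces, Marcel Dekker, 1972.
\end{thebibliography}
\end{document}
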